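\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{restateone}{Theorem \ref{thm:gap} {\normalfont(Restated)}}
\newtheorem*{restatetwo}{Theorem \ref{thm:long} {\normalfont(Restated)}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bC}{\overline{C}}
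\newcommand{\bH}{\overline{H}}

\title{Equivariant knots and the differentials on HOMFLY--PT homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Khovanov--Rozansky homology by cutting symmetric diagrams into tangles. For every $n$ we obtain a strongly invertible ribbon knot whose reduced HOMFLY--PT homology is two-dimensional in its top $a$-degree and vanishes in the next $n-1$ even $a$-degrees. This disproves the conjecture of Dunfield, Gukov and Rasmussen that HOMFLY--PT homology has a \emph{canceling differential}. By cabling, we show for every $N \geq 1$ that Rasmussen's spectral sequence to $\sll_N$ homology can have non-zero differentials on arbitrarily late pages.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\emph{HOMFLY--PT homology} is the triply graded link homology of Khovanov and Rozansky \cite{KR2}. Its study has been guided by the conjectures of Dunfield, Gukov and Rasmussen \cite{DGR}. They predicted that the reduced homology $\cH(K)$ of a knot has a symmetry, and that it carries differentials $d_N$ whose homologies are the reduced $\sll_N$ homologies $\bH_N(K)$ of \cite{KR1}. The symmetry is now a theorem \cite{GHM}. Rasmussen \cite{Ras} constructed the maps $d_N$, but only as the first differentials of spectral sequences.

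In \cite{Sano}, Sano extends involutive Khovanov homology to tangles. He cuts a symmetric diagram into pieces, reduces the complex of each piece as in \cite{BN}, lets the symmetry take care of the counterpart pieces, and follows a distinguished cycle through the reduction. For the pretzel knots $P(-p,p,-p)$, which have three twist regions, this separates a slice disk $D$ from its image $\tau D$ under the strong inversion.

In this paper, we likewise compare a disk with its symmetric image, by reducing the $\sll_M$ complex, with $M$ large, of a symmetric diagram that contains a whole grid of twist regions. In a long range of degrees the reduced complex falls into two summands, one for $D$ and one for $\tau D$. This prevents the cancellation predicted in \cite{DGR}.

\subsection*{Motivating problem}

We work over $\CC$. Let $\cP_K(a,q,t)$ be the Poincar\'e polynomial of $\cH(K)$. We normalize it so that $\cP_K(q^M,q,t)$ is the Poincar\'e polynomial of $\bH_M(K)$ for large $M$, and so that the right-handed trefoil has $a^2q^{-2}+a^2q^2t^2+a^4t^3$. Only even powers of $a$ occur. For each $N \geq 1$, Rasmussen's spectral sequence $E(N)$ starts at $\cH(K)$ and converges to $\bH_N(K)$ \cite[Theorem 2]{Ras}. Its $k$-th differential $d_N^{(k)}$ has degree $a^{2k}q^{-2Nk}t$.

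Since $\bH_1(K) \cong \CC$, the conjectured differential $d_1$ should cancel all generators of $\cH(K)$ but one. Whatever its definition, its existence requires a positive answer to the following.

\begin{question}[\cite{DGR}]
\label{q:dgr}
Can one always write
\[
    \cP_K = (a/q)^{S} + (1 + a^2q^{-2}t)\,Q
\]
with $S$ an integer and $Q$ a Laurent polynomial with non-negative coefficients?
\end{question}

The prediction for general $N$ would follow from the degeneration of $E(N)$, which was left open in \cite{Ras}.

\begin{question}
\label{q:ras}
Does $E(N)$ degenerate after its first differential? If not, does it degenerate at a page that is independent of the knot?
\end{question}

We answer both questions in the negative.

\begin{maintheorem}
\label{thm:gap}
For every $n \geq 1$ there is a strongly invertible ribbon knot $K_n$ such that
\[
    \cP_{K_n}(a,q,t) = 2 + (\text{terms of $a$-degree at most } -2n).
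\]
\end{maintheorem}

\begin{corollary}
\label{cor:dgr}
For $n \geq 2$, no differential on $\cH(K_n)$ that changes the $a$-degree by $\pm 2$ has one-dimensional homology. In particular, Question \ref{q:dgr} has a negative answer. Moreover, $d_1^{(k)} \neq 0$ on $K_n$ for some $k \geq n$.
\end{corollary}

Indeed, the two generators of $a$-degree $0$ lie in the same tridegree, so one of them has to cancel against a generator of $a$-degree at most $-2n$. The same reasoning applies to the spectral sequence $E(-1)$ of \cite[Theorem 3]{Ras}, which also has a one-dimensional limit. Thus the conjecture cannot be repaired by allowing finitely many further differentials of fixed degrees.

For $N \geq 2$ the limit of $E(N)$ is large, and a different argument is needed.

\begin{maintheorem}
\label{thm:long}
Let $N, n \geq 1$. For all sufficiently large $m$, the $(N, Nm+1)$-cable of $K_n$ has $d_N^{(k)} \neq 0$ for some $k \geq n$.
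\end{maintheorem}

The case $N=2$ is the spectral sequence from HOMFLY--PT homology to reduced Khovanov homology. The most detailed study of these spectral sequences that we know of is that of Chandler and Gorsky \cite{CG}, based on the computations of Nakagane and Sano \cite{NS} for knots with up to $11$ crossings. To our knowledge, differentials of unbounded length were not known for any $N$. The earlier result closest in spirit is the counterexample of Manolescu and Marengon \cite{MM} to the Knight Move Conjecture, where a full twist produces a long differential in Lee's spectral sequence.

\subsection*{Symmetric tangle decomposition}

The knot $K_n$ is obtained from a planar circle by inserting full twists on many triples of strands. The complex of one such twist reduces to pieces of two types, corresponding to the two ways of turning back a pair of adjacent strands. The complex of $K_n$ then decomposes according to \emph{states}, which assign a type to every twist. Morton's inequality \cite{Mor} bounds the $a$-degrees occurring in a state in terms of its number of circles.

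The two constant states have the largest number of circles, and $\tau$ exchanges them. The differential changes one twist at a time, and every passage from one constant state to the other goes through states with far fewer circles. This gives the two summands. For Theorem \ref{thm:gap}, we show that each summand has the homology of the unknot. For Theorem \ref{thm:long}, we find a cycle in each summand of the cable, and show that the two cycles become proportional in $\sll_N$ homology.

Several ideas are borrowed. Hayden \cite{Hay} proposed interlocking local moves to keep two disks far apart. The approximation of a twist by a complex of turnbacks goes back to Rozansky \cite{Roz}, and the structure of high powers of the full twist used in Section \ref{sec:cables} is familiar from \cite{AH}. The left inverse of a ribbon map comes from \cite{Zem, LZ}. The relation between $E(N)$ and deformed potentials follows \cite{Ras}; see also \cite{LL}. The row and column argument of Section \ref{sec:knots} is the usual one for the tree-width of a grid.

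\subsection*{Future directions}

Our examples are large: the diagram of $K_n$ has $24n(8n-1)$ crossings. We do not know the smallest knot for which Question \ref{q:dgr} fails. For $N \geq 2$, we also do not know whether the failure of degeneration can be read off from the Poincar\'e polynomials alone.

\subsection*{Organization}

Section \ref{sec:kr} recalls Khovanov--Rozansky complexes of tangles and relates $E(N)$ to torsion in a deformed complex. Section \ref{sec:knots} constructs the knots and studies their states. Section \ref{sec:reducing} reduces the twist regions and splits the complex. Theorems \ref{thm:gap} and \ref{thm:long} are proved in Sections \ref{sec:gap} and \ref{sec:cables}. No computer calculation is used.

\section{Khovanov--Rozansky homology for tangles}
\label{sec:kr}

\subsection{The complexes}

Fix $M \geq 2$. We use two choices of a ground ring $R$ and a polynomial $P$, the derivative of the potential:
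\[
    R = \CC,\ P = x^M, \qquad\text{or}\qquad R = \CC[c],\ P = x^M + cx^N \quad (1 \leq N < M).
\]
Here $\deg x = -2$ and $\deg c = -2(M-N)$. Put $\cA = R[x]/(P)$. An oriented tangle diagram $X$ has a bounded complex $[X]$ over a homotopy category of graded matrix factorizations \cite{KR1, Kra, Wu2}. We ignore the $\mathbb{Z}/2$-grading. A positive and a negative crossing have the complexes
\begin{equation}
\label{eq:crossing}
    \bigl(\, \underline{q^{M-1}X_0} \to q^{M}B \,\bigr), \qquad
    \bigl(\, q^{-M}B \to \underline{q^{1-M}X_0} \,\bigr),
\end{equation}
where $X_0$ is the oriented smoothing, $B$ is the wide edge, and the underlined term is in homological degree $0$. These conventions differ from those of \cite{Ras} by mirroring and by the signs of the $a$- and $q$-gradings.

We use the following standard properties, from the same references.
\begin{enumerate}[label=(F\arabic*)]
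    \item Gluing of diagrams corresponds to the tensor product. An isotopy rel boundary induces a homotopy equivalence, linear over the boundary variables. The variables at two points of the same strand act by homotopic maps.
    \item The homology of a closed web is a free graded $R$-module whose graded rank is the MOY polynomial \cite{MOY}. It is free over the copy of $\cA$ at any ordinary edge.
    \item Let $Y$ be a crossingless tangle with $k$ arcs. The morphisms from $Y$ to a web $\Gamma$ form the homology of the closed web $\Gamma \cup Y$, shifted by $q^{-k(M-1)}$. The endomorphisms of $Y$ are polynomials in the boundary variables.
    \item A circle has homology $\cA$, with $1$ in degree $M-1$. Let $\epsilon \colon \cA \to R$ take the coefficient of $x^{M-1}$. A saddle induces a morphism of degree $1-M$. Followed by the reverse saddle, it gives a non-zero scalar times
    \[
        \delta(x,y) = \frac{P(x)-P(y)}{x-y},
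    \]
    where $x,y$ are variables on the two arcs.
\end{enumerate}
For a closed diagram $D$ with a base point, $\bC_P(D)$ denotes the \emph{reduced complex}. It is obtained by taking the homology of each web and setting the variable at the base point to zero, with gradings normalized so that the unknot has $R$ in bidegree $(0,0)$. For $P = x^M$ its homology is $\bH_M$.

\subsection{Two estimates}

We will let $M$ grow while the diagrams stay fixed. The symbol $O(1)$ denotes a quantity bounded independently of $M$. We write $X\{k\}$ for the complex $[X]$ with a quantum shift of $kM + O(1)$ and any homological shift.

A complex is \emph{built from} a finite list of complexes if it is homotopy equivalent to their direct sum with the differential perturbed by strictly triangular terms, that is, to an iterated mapping cone. This relation is transitive and compatible with gluing.

Let $w(X)$ be the writhe of $X$, and $o(X)$ the number of closed circles in its oriented smoothing. The first lemma is a form of Morton's inequality; compare \cite{Wu0}.

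\begin{lemma}
\label{lem:morton}
Every homogeneous element of $\bC_P(D)$ has quantum degree at most
\[
    M\bigl(w(D) + o(D) - 1\bigr) + O(1).
\]
If $Y$ is crossingless with $k$ arcs, every morphism from $Y$ to a term of $[X]$ has degree at most $M\bigl(w(X) + o(X \cup Y) - k\bigr) + O(1)$.
\end{lemma}

\begin{proof}
Each term of $[D]$ is a web $\Gamma$ shifted by $Mw(D) + O(1)$. Use \eqref{eq:crossing} to express every wide edge through a crossing and a smoothing. The MOY polynomial of $\Gamma$ becomes a sum of terms
\[
    \pm q^{O(1)}\, q^{-Mw(D')}\, p_{D'}(q^M, q),
\]
where $D'$ has the same Seifert circles as $D$ and $p_{D'}$ is the unreduced HOMFLY--PT polynomial. By \cite{Mor}, the $a$-degree of $p_{D'}$ is at most $w(D') + o(D)$. So the MOY polynomial has degree at most $Mo(D) + O(1)$. Since $R$ lies in non-positive degrees, the two claims follow from (F2) and (F3).
\end{proof}

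\begin{lemma}
\label{lem:skein}
Let $X_-, X_0, X_+$ be a skein triple. There is an exact triangle
\[
    \Pi \longrightarrow [X_-] \longrightarrow X_+\{-2\}
\]
with $\Pi$ built from two copies of $X_0\{-1\}$. Consequently, $[X_+]$ is built from $X_-\{2\}$ and two copies of $X_0\{1\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:crossing}, $[X_-]$ has the subcomplex $X_0\{-1\}$ with quotient $q^{-M}B$. Up to homological shift, $q^MB$ is equivalent to the cone of the projection $[X_+] \to q^{M-1}X_0$. Substituting gives the triangle, and rotating it gives the last claim.
\end{proof}

\subsection{Rasmussen's spectral sequences}

\begin{proposition}
\label{prop:torsion}
Let $K$ be a knot and $N \geq 1$. Take $P = x^M + cx^N$ with $M$ sufficiently large.
\begin{enumerate}
    \item The rank of $H^i(\bC_P(K))$ over $R$ is $\dim \bH_N^{\,i}(K)$.
    \item $H(\bC_P(K))$ has a summand $R/(c^k)$ if and only if $d_N^{(k)} \neq 0$.
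\end{enumerate}
\end{proposition}

\begin{proof}
We recall the construction of \cite[Sections 2--5]{Ras}. A braid diagram of $K$ gives, for any potential, a reduced complex with differentials $d_+$, $d_-$ and $d_v$. The homology of each resolution with respect to $d_+ + d_-$ is the reduced homology of that web. Only $d_-$ depends on the potential, and it does so linearly.

Let $H^+$ be the homology of $d_+$, and let $d_P$ be the map induced on it by $d_-$. Then $\cH(K) = H(H^+, d_v)$, and this space is finite-dimensional. The map $d_{x^N}$ has degree $a^2q^{-2N}t$, and $E(N)$ is the spectral sequence of $(H^+, d_v + d_{x^N})$ filtered by the $a$-degree. Rasmussen shows that the homology of $(H^+, d_{x^M})$ is concentrated in a single horizontal grading.

For each resolution, $(H^+[c], d_P)$ is a complex of free graded $R$-modules whose generators are bounded above in quantum degree. Modulo $c$ it is $(H^+, d_{x^M})$. By the graded Nakayama lemma, its homology is also concentrated in a single horizontal grading. It therefore agrees, naturally, with the homology of $d_+ + d_-$. Truncating in the horizontal grading shows that
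\[
    \bigl(H^+[c],\ d_v + d_{x^M} + c\,d_{x^N}\bigr)
\]
is quasi-isomorphic to $\bC_P(K)$.

Choose a homogeneous deformation retraction of $(H^+, d_v)$ onto $\cH(K)$, and apply the homological perturbation lemma. The resulting differential on $\cH(K)[c]$ is a finite sum indexed by words in $d_{x^M}$ and $c\,d_{x^N}$. A word containing $d_{x^M}$ lowers the $q$-degree of $\cH(K)$ by at least $2M$, so it acts as zero for large $M$. What remains is $\sum_k c^k \partial_k$, where $\partial_k$ raises the $a$-degree by $2k$.

At $c = 1$ this is a filtered complex with spectral sequence $E(N)$. Decompose it into one-term and two-term filtered complexes. Over $R$, a surviving generator gives a copy of $R$, and a pair cancelled by $d_N^{(k)}$ gives $R \xrightarrow{c^k} R$.
\end{proof}

\section{A family of equivariant knots}
\label{sec:knots}

\subsection{Construction}

Fix $n \geq 1$. Draw $8n+1$ parallel strands around an annulus in $S^2$, numbered from the inside. \emph{Gap $k$} lies between strands $k$ and $k+1$. Gaps $0$ and $8n+1$ contain the inner and the outer complementary disk.

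Let $Z$ be the crossingless tangle that joins incoming strand $k$ to outgoing strand $k+2$ for $k \leq 8n-1$, caps off incoming strands $8n$ and $8n+1$, and joins outgoing strands $1$ and $2$. The closure of $Z$ is a single circle, a double spiral. Orient it; adjacent strands are then antiparallel. The odd gaps form one complementary disk of the circle, which we color \emph{white}, and the even gaps form the other, colored \emph{black}. The white disk is a strip that starts in gap $1$, runs through gaps $3, 5, \ldots$ in turn, and ends in the outer disk.

\begin{definition}
Let $T_k$ be the right-handed full twist on strands $k-1, k, k+1$. The knot $K_n$ is the closure of
\[
    (T_2 T_3 \cdots T_{8n})^{4n}\, Z.
\]
The letter $T_k$ in the $i$-th factor is called the \emph{site} $(k,i)$. It is \emph{odd} or \emph{even} according to $k$. There are $V = 4n(8n-1)$ sites.
\end{definition}

Consider the rotation of $S^2$ that exchanges the inner and outer disks and fixes the center of $Z$. It reverses the order of the letters and sends $T_k$ to $T_{8n+2-k}$, so it preserves the diagram. Its two fixed points lie on the knot. Hence it extends to a strong inversion $\tau$ of $K_n$. It sends gap $k$ to gap $8n+1-k$, so it \emph{exchanges white and black}.

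Enclose each site in a small box. The box spans one white gap and one black gap. The boxes cut the white strip into $V+1$ disks, called \emph{faces}, which are linearly ordered along the strip. Three faces meet the box of a site $(k,i)$. Two of them, its \emph{end faces}, precede and follow it in the white gap that it spans. The third, its \emph{side face}, lies in gap $k-2$ if $k$ is odd, and in gap $k+1$ if $k$ is even.

At each site, let $\sY_+$ be the crossingless tangle in which the two strands bounding the white gap turn back, on both sides, while the third strand runs through. Define $\sY_-$ likewise with the black gap. Thus $\sY_+$ keeps the three faces apart, while $\sY_-$ joins them.

A full twist followed by $\sY_\pm$ is isotopic to $\sY_\pm$. So $V$ saddles turn $K_n$ into the $(V+1)$-component unlink having $\sY_+$ at every site. This gives a ribbon disk $D$, and using $\sY_-$ gives $\tau D$.

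\subsection{States}

A \emph{state} is a set $S$ of sites. Place $\sY_-$ at the sites in $S$ and $\sY_+$ at the others, and let $\nu(S)$ be the resulting number of circles. Define the \emph{energy} of $S$ by
\[
    \cE(S) = \tfrac12 \bigl(V + 1 - \nu(S)\bigr).
\]
Joining the two end faces of every site in $S$ groups the faces into \emph{intervals} of the strip. Joining the side faces as well groups the intervals into \emph{clusters}.

\begin{lemma}
\label{lem:energy}
$\cE(S)$ is the number of intervals minus the number of clusters.
\end{lemma}

\begin{proof}
The circles bound a planar surface. It consists of the $V+1$ faces and one disk for each site of $S$, attached along three arcs. Its Euler characteristic is $V + 1 - 2|S|$, and its components are the clusters. If there are $k$ of these, then $\nu(S) = 2k - (V+1) + 2|S|$. Hence $\cE(S) = (V + 1 - |S|) - k$, and $V+1-|S|$ is the number of intervals.
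\end{proof}

A \emph{column} is the set of sites $(k,i)$ with $i$ fixed. A \emph{row} is the set of sites spanning a fixed white gap. There are $4n$ columns and $4n$ rows, and every row meets every column. A row or column is \emph{positive} if it is disjoint from $S$, \emph{negative} if it is contained in $S$, and \emph{mixed} otherwise.

\begin{lemma}
\label{lem:mixed}
At most $4\cE(S) + 2$ rows and at most $4\cE(S)+2$ columns are mixed.
\end{lemma}

\begin{proof}
Call a cluster \emph{active} if it contains the faces of some site of $S$. We first show that at most one active cluster is a single interval.

Such an interval contains some sites of $S$ together with their side faces. Along the strip, the side face of an odd site comes before the site and is separated from it by $4n-1$ even sites. So the interval contains an even site; let $(k,i)$ be the last one. If $k < 8n$, its side face comes after it and is separated from it by $4n-1$ even sites, which is impossible. Hence $k = 8n$, and the interval contains the outer disk. This proves the claim.

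By Lemma \ref{lem:energy}, the active clusters now contain at most $2\cE(S)+1$ intervals in total. Let $\partial S$ be the set of sites outside $S$ that have an end face in an active cluster. An interval abuts at most two sites outside $S$, so $|\partial S| \leq 4\cE(S) + 2$.

It remains to see that each mixed row or column meets $\partial S$. It contains two consecutive sites, exactly one of which is in $S$. Consecutive sites of a row share an end face. Consecutive sites $(k,i), (k+1,i)$ of a column share an end face if $k$ is odd. If $k$ is even, the side face of each is an end face of the other. In all cases, the site outside $S$ belongs to $\partial S$.
\end{proof}

Call $S$ \emph{low} if $\cE(S) \leq n-1$. A low state has at least two unmixed rows and at least two unmixed columns. Since every row meets every column, the unmixed columns are either all positive or all negative. We call this the \emph{sign} of $S$. The empty state is low and positive, and the full state is low and negative.

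\begin{corollary}
\label{cor:sign}
Two low states that differ at one site have the same sign.
\end{corollary}

\begin{proof}
The first state has an unmixed column that avoids the site.
\end{proof}

\section{Reducing the complex}
\label{sec:reducing}

We treat $K_n$ and its cables together. For Theorem \ref{thm:gap}, only the case $N=1$ is needed.

\subsection{Cabled twists}

Write $\Delta^2$ for the right-handed full twist on a specified group of strands. Replace each strand of $K_n$ by a ribbon of $N$ parallel strands. At every site put the tangle
\[
    G = \Delta^2_{3N}\, \Delta_{(1)}^{-2}\, \Delta_{(2)}^{2}\, \Delta_{(3)}^{-2},
\]
where the subscript $(i)$ refers to the $i$-th of the three ribbons. This is the blackboard cable of $T_k$ with two full twists added to the middle ribbon. As $T_k$ has writhe $-2$, the resulting cable has the Seifert framing.

Choose one more box, on a ribbon away from the sites, and put the base point next to it. Let $K_n(X)$ be the diagram with $X$ in this box, and let $\widehat{X}$ be the closure of $X$. In this section $X$ is a positive braid $\beta$ of length $b$ whose closure is a knot.

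For $0 \leq j \leq N$, let $\sY_j$ be the crossingless tangle with $j$ nested turnbacks across the white gap and $N-j$ nested turnbacks across the black gap. Number the strands of each ribbon $1, \ldots, N$ starting from its white side, and call the strands numbered $\ell$ the \emph{$\ell$-th layer}. Then $\sY_j$ restricts to $\sY_+$ on the layers $\ell \leq j$ and to $\sY_-$ on the others.

Nested turnbacks pass through $\Delta^2_{3N}$, leaving a full twist on the third ribbon, and a twist on one side of the turnbacks slides to the other side. Hence there are isotopies
\begin{equation}
\label{eq:absorb}
    G\,\sY_N \simeq \sY_N, \qquad G\,\sY_0 \simeq \sY_0.
\end{equation}

\begin{definition}
A \emph{model} of $G$ is a way of building $[G]$ from \emph{pieces} $X\{k\}$, with the diagrams $X$ and integers $k$ independent of $M$, such that for every piece
\begin{enumerate}
    \item the oriented smoothing of $X$ is some $\sY_j$ together with closed circles, and
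    \item $k + w(X) + o(X) \leq -N$.
\end{enumerate}
We call $j$ the \emph{type} of the piece, and $-N - k - w(X) - o(X)$ its \emph{excess}.
\end{definition}

For $N=1$ there is a simple model. Write $G = AJ$, where $A$ is the clasp of the two strands bounding the white gap, and $J$ is the loop of the third strand around these two. With the strands numbered so that $A = \sigma_1^2$, we have $J = \sigma_2\sigma_1^2\sigma_2$. The crossings of $A$ are negative. By Lemma \ref{lem:skein}, $[G]$ is built from $J\{-2\}$ and two copies of $\sY_+\{-1\}$. The diagram $J$ has writhe $0$, and its oriented smoothing is $\sY_-$ with one closed circle.

To cable this, put $A_{p,r} = \Delta_{p+r}^2 \Delta_p^{-2}\Delta_r^{-2}$. This is the braid in which a group of $p$ strands loops once around the adjacent group of $r$ strands. Let $\sU_j$ denote $j$ nested turnbacks between the two groups.

\begin{lemma}
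\label{lem:clasp}
Suppose that the first $p$ strands are oriented one way and the last $r$ the other way. Then $[A_{p,r}]$ is built from complexes $(\gamma\, \sU_j\, \gamma')\{k\}$, with $\gamma, \gamma' \in B_p \times B_r$ and
\[
    k + w(\gamma\gamma') = -2pr + j.
\]
\end{lemma}

\begin{proof}
There is nothing to prove if $p=0$ or $r=0$. For $p=1$, write $A_{1,r} = \sigma_1 \cdots \sigma_{r-1}\sigma_r^2\sigma_{r-1} \cdots \sigma_1$ and apply Lemma \ref{lem:skein} to a crossing of $\sigma_r^2$. Switching it gives $A_{1,r-1}\{-2\}$. After smoothing it, slide the two turnbacks back to the first position. This gives $(\gamma\,\sU_1\gamma')\{-1\}$, with $\gamma, \gamma' \in B_r$ of total writhe $-2(r-1)$. Induction on $r$ proves the case $p=1$, with all braids in $B_r$.

For $p > 1$, use induction on $p$ and the identity
\[
    A_{p,r} = A_{1,r}\, A', \qquad A' = A_{p-1,r+1}\, A_{p-1,1}^{-1},
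\]
where $A_{1,r}$ acts on the last $r+1$ strands. Decompose the factor $A_{1,r}$ as above.

Its piece without turnbacks has shift $-2r$. It leaves $A'$, which is a conjugate of $A_{p-1,r}$ by an element of $B_p$. By induction we obtain pieces with $k + w = -2r - 2(p-1)r + j$, as required.

The other pieces are $\gamma\,\sU_1\gamma'$, with $k + w = -2r+1$, and $\gamma'$ commutes with $A'$. The turnback slides through $A_{p-1,r+1}$ and reduces it to $A_{p-1,r-1}$. The remaining factor $A_{p-1,1}^{-1}$ lies in $B_p$ and has writhe $-2(p-1)$. By induction we obtain pieces with $j+1$ turnbacks and
\[
    k + w = (-2r+1) - 2(p-1) - 2(p-1)(r-1) + j = -2pr + (j+1). \qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:model}
$G$ has a model for every $N$.
\end{proposition}

\begin{proof}
The tangle $G$ is invariant under rotation of the plane by $\pi$, so we may assume that the white gap lies between the first two ribbons. Write
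\[
    G = A_{N,N}\, A_{2N,N}\, \Delta_{(2)}^4,
\]
and decompose $A_{N,N}$ by Lemma \ref{lem:clasp}. In a piece $\gamma\,\sU_j\gamma'$, the braid $\gamma'$ commutes with $A_{2N,N}$. The turnbacks then slide through $A_{2N,N}$ and reduce it to $A_{2i,N}$, where $i = N-j$.

Draw $A_{2i,N}$ so that the third ribbon crosses $i$ antiparallel strands, then $i$ parallel strands, and then returns. This diagram has writhe $0$. Its oriented smoothing has $i$ nested turnbacks across the black gap and $i$ closed circles. The braids $\gamma$, $\gamma'$ and $\Delta_{(2)}^4$ only involve parallel strands, so they smooth to the identity. The piece therefore has type $j$, and
\[
    k + w + o = (-2N^2 + j) + 2N(N-1) + (N-j) = -N. \qedhere
\]
\end{proof}

\subsection{The two summands}

Choose a model at each site and glue. The result is a complex $C$ equivalent to $\bC_P(K_n(\beta))$. As a module, it is a direct sum over the choices of one piece at each site. Each component of its differential changes the piece at no more than one site.

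A choice of pieces determines a state $S_\ell$ in each layer $\ell$. The oriented smoothing of the corresponding diagram consists of the closed circles inside the pieces and $\sum_\ell \nu(S_\ell)$ further circles. By Lemma \ref{lem:morton}, the corresponding summand lies in quantum degrees at most
\begin{equation}
\label{eq:bound}
    M\Bigl(b + N - 1 - 2\sum_{\ell} \cE(S_\ell) - \text{total excess}\Bigr) + O(1).
\end{equation}
We call the range of quantum degrees greater than $M(b + N - 2n)$ the \emph{window}. For large $M$, only choices for which $S_1$ is low contribute to the window. Let $C^+$ and $C^-$ be the parts of $C$ in the window for which $S_1$ is positive and negative, respectively.

\begin{proposition}
\label{prop:split}
For large $M$, the part of $C$ in the window is the direct sum of complexes $C^+ \oplus C^-$. Multiplication by $c$ respects this decomposition within the window. The homology of $C^\pm$ does not depend on the chosen models.
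\end{proposition}

\begin{proof}
The differential preserves the quantum degree and changes $S_1$ at no more than one site. By Corollary \ref{cor:sign}, it preserves the sign. Multiplication by $c$ does not change the pieces.

To compare two systems of models, change the model at one site at a time. The resulting equivalences and homotopies again change $S_1$ at no more than one site, so they also preserve the sign.
\end{proof}

\section{The gap in the $a$-grading}
\label{sec:gap}

In this section $N=1$, $b = 0$ and $P = x^M$, so the window consists of the quantum degrees greater than $M(1-2n)$. We compute $H(C^+)$ with a model adapted to the white gaps. Recall that $G = AJ$.

\begin{lemma}
\label{lem:tower}
There is a complex $\Pi$, whose terms are sums of objects $\sY_+\{k\}$ with $k \leq -1$, and there are exact triangles
\[
    \Pi \longrightarrow [\one] \longrightarrow A^{-n}\{-2n\},
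    \qquad
    \Pi \longrightarrow [G] \longrightarrow Q := (GA^{-n})\{-2n\}.
\]
Moreover, $Q$ is built from $J\{-2\}$ and objects $\sY_+\{k\}$ with $k \leq -3$.
\end{lemma}

\begin{proof}
After a second Reidemeister move, $A^{-i}$ has a negative crossing. Switching it gives $A^{-i-1}$, and smoothing it gives $\sY_+$. Applying Lemma \ref{lem:skein} for $i = 0, \ldots, n-1$ yields the first triangle.

For the second triangle, tensor the first with $[G]$. We need to know that $[G] \otimes \Pi \simeq \Pi$. By \eqref{eq:absorb}, $[G] \otimes \sY_+ \simeq \sY_+$. By (F1) and (F3), this equivalence commutes up to homotopy with all endomorphisms of $\sY_+$. Apply it to every term of $\Pi$. The result is a complex with the same terms as $\Pi$, in the same homological degrees. Its differential is the map induced between adjacent terms, which is the differential of $\Pi$.

Finally, $GA^{-n} = JA^{1-n}$. Apply the last claim of Lemma \ref{lem:skein} $n-1$ times to remove the factor $A^{1-n}$. The switched diagram ends as $J\{-2\}$, and the smoothed diagrams are $\sY_+\{k\}$ with $k = -2n+1, -2n+3, \ldots, -3$.
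\end{proof}

The lemma gives a model of $G$. The pieces in $\Pi$ are all copies of $\sY_+$. Among the pieces in $Q$, one is $J\{-2\}$, which smooths to $\sY_-$, and the others are copies of $\sY_+$ with excess at least $2$.

\begin{proposition}
\label{prop:unknot}
For large $M$, $H(C^+)$ is one-dimensional and lies in bidegree $(0,0)$.
\end{proposition}

\begin{proof}
Use this model at every site. Then $C$ is filtered, with one quotient $C_W$ for each set $W$ of sites: it has $Q$ at the sites in $W$ and $\Pi$ elsewhere. The filtration is compatible with the splitting of Proposition \ref{prop:split}, so $C^+$ is filtered with quotients $C_W^+$. There are three cases.

\medskip\noindent
\textbf{(1) $W$ meets every column.} We claim that $C_W^+ = 0$. Suppose that some choice of pieces contributes to it, and let $S \subset W$ be its state. Every site of $W \setminus S$ has excess at least $2$, so \eqref{eq:bound} gives
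\[
    \cE(S) + |W \setminus S| \leq n-1.
\]
Since $S$ is positive, every column meeting $S$ is mixed. By Lemma \ref{lem:mixed}, the number of columns meeting $W$ is at most
\[
    4\cE(S) + 2 + |W \setminus S| \leq 4n-2.
\]
This is a contradiction, as there are $4n$ columns.

\medskip\noindent
\textbf{(2) $W$ is non-empty and misses some column.} We claim that $C_W$ is acyclic in the window, so that its summand $C_W^+$ is acyclic too. Let $L$ be the link with $JA^{1-n}$ at the sites of $W$ and $\sY_+$ at the others. Then $C_W$ is built from copies of $L\{k\}$ with
\[
    k \leq -2n|W| - (V - |W|).
\]

Go once around the annulus, starting at the missed column, and visit the sites of $W$ in order. We remove their tangles one by one. Suppose that those before $v$ have been replaced by identity tangles. Follow the white strip backwards from $v$ until it ends, either at a copy of $\sY_+$ or at the start of the strip. It cannot pass the missed column, which cuts every white gap. So this part of the strip is bounded by a crossingless turnback, attached to the two strands of the clasp at $v$. The turnback slides through $J$ and unwinds $A^{1-n}$. Hence the tangle at $v$ can be replaced by the identity.

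At the end we have a crossingless diagram of $L$ with $V + 1 - |W|$ circles. By Lemma \ref{lem:morton}, the reduced homology of $L\{k\}$ lies in degrees at most $-2nM|W| + O(1)$, which is outside the window.

\medskip\noindent
\textbf{(3) $W$ is empty.} Every choice of pieces has the empty state, so $C_\emptyset^+$ is all of $C_\emptyset$ in the window. To compute it, take the planar circle with no twists, and decompose the identity tangle at each site by the first triangle of Lemma \ref{lem:tower}. This filters the complex of the unknot, with quotients $C'_W$, and $C'_\emptyset = C_\emptyset$.

For $W \neq \emptyset$, the complex $C'_W$ is built from shifts of the link obtained by twisting the white strip at the sites of $W$ and cutting it at the others. This is again an unlink with $V+1-|W|$ components, and the shifts are as in case (2). So $C'_W$ is acyclic in the window. There $C_\emptyset$ therefore has the homology of the unknot.
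\end{proof}

\begin{restateone}
For every $n \geq 1$ there is a strongly invertible ribbon knot $K_n$ such that $\cP_{K_n} = 2 + (\text{terms of $a$-degree at most } -2n)$.
\end{restateone}

\begin{proof}
We saw in Section \ref{sec:knots} that $K_n$ is strongly invertible and ribbon. The rotation $\tau$ preserves the diagram, permutes the columns and exchanges $\sY_+$ with $\sY_-$. It therefore exchanges positive and negative low states, and carries the model of Lemma \ref{lem:tower} to another model.

The proof of Proposition \ref{prop:unknot} does not depend on the orientation of the knot or on the position of the base point. Applied to the rotated diagram, it computes $H(C^-)$ in the rotated model. By Proposition \ref{prop:split}, $H(C^-)$ is also one-dimensional, in bidegree $(0,0)$.

Thus for large $M$, the part of $\bH_M(K_n)$ in quantum degrees greater than $M(1-2n)$ is $\CC^2$, in bidegree $(0,0)$. By \cite[Theorem 1]{Ras}, the Poincar\'e polynomial of $\bH_M(K_n)$ is $\cP_{K_n}(q^M,q,t)$ for large $M$. A monomial $a^iq^jt^l$ with $i \geq 2-2n$ contributes to the window for large $M$. So it must have $l = 0$ and $Mi + j = 0$ for all large $M$, which forces $i = j = 0$.
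\end{proof}

\section{Long differentials for cables}
\label{sec:cables}

For $N=1$, Theorem \ref{thm:long} follows from Theorem \ref{thm:gap} as explained after Corollary \ref{cor:dgr}. Let $N \geq 2$, and put
\[
    \beta = \Delta^{2m}\sigma_1 \cdots \sigma_{N-1} \in B_N.
\]
Then $K_n(\beta)$ is the $(N,Nm+1)$-cable of $K_n$. As before, $b$ is the length of $\beta$.

\subsection{The cycles of the two disks}

\begin{lemma}
\label{lem:ribbon}
For any complex $X$ of webs in the box, there are chain maps
\[
    F_\pm \colon \bC_P(\widehat{X}) \longrightarrow \bC_P(K_n(X))
\]
of bidegree $(0,0)$. They are natural in $X$ and have left homotopy inverses. If $X = [\beta]$ and $M$ is large, then $F_\pm$ takes values in $C^\pm$ within the window.
\end{lemma}

\begin{proof}
We describe $F_+$; for $F_-$, replace $\sY_N$ by $\sY_0$ and white by black. Using \eqref{eq:absorb} and $N$ saddles, define
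\[
    f \colon \sY_N \simeq [G\,\sY_N] \longrightarrow [G],
\]
a map of degree $N(1-M)$. The diagram with $\sY_N$ at every site consists of $\widehat{X}$, which lies around one face, and $N$ circles around each of the other $V$ faces. Let $F_+$ label these $NV$ circles by $1$ and then apply $f$ at every site. It has degree zero and does not involve the box.

The reverse saddles give $g \colon [G] \to \sY_N$. By (F1) and (F4), $gf$ is homotopic to a non-zero scalar times $\prod_{\ell} \delta(x_\ell, y_\ell)$, where $x_\ell, y_\ell$ lie on the $\ell$-th layer of the two end faces. Apply $g$ at every site, and then $\epsilon$ to each of the $NV$ circles. The faces are linearly ordered, so we may remove the circles starting from the two ends of the strip and working towards the face of $\widehat{X}$. At each step the variable $y$ of the circle occurs in a single factor $\delta(x,y)$, and applying $\epsilon$ in $y$ gives $1$. So the composite with $F_+$ is homotopic to a non-zero multiple of the identity.

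For the last claim, note that $\sY_i \cup \sY_j$ has $3N - 2|i-j|$ circles. By Lemma \ref{lem:morton}, a morphism from $\sY_i$ to a piece of type $j$ has degree at most
\[
    M(-N - 2|i-j|) + O(1).
\]
For $i \neq j$ and large $M$ this is less than $N(1-M)$. Hence $f$ only has components in pieces of type $N$, and $F_+$ lands in the empty state. Likewise, $F_-$ lands in the full state.
\end{proof}

\subsection{The top homological degree}

We now use the colored theory \cite{Wu1, Wu2}, for $M \geq N$. Let $\Theta = \Theta_N$ be the web that merges $N$ parallel strands into one edge of color $N$ and splits it again. A web is \emph{braid-like} if all of its edges run in the direction of the braid. We need the following facts.
\begin{enumerate}[label=(W\arabic*)]
    \item Vertices can be slid across crossings. For a braid-like web $X$, the product $X \otimes \Theta$ is a sum of shifts of $\Theta$. Both $[\sigma_i] \otimes \Theta$ and $\Theta \otimes [\sigma_i]$ are equivalent to $q^{M+1}\Theta$ in homological degree $1$.
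    \item Sliding a vertex replaces $k$ positive crossings with a single strand by one crossing of colors $(k,1)$. Its complex has two terms, in homological degrees $k-1$ and $k$. The latter is the web that merges the two edges, with quantum shift $kM + O(1)$.
    \item The homology of $\widehat{\Theta}$ has graded rank $[M][M-1]\cdots[M-N+1]$. It is generated over $R[x_1, \ldots, x_N]$ by its element of top degree.
    \item Suppose that $M=N$ and $P = x^N$. A crossing of two edges of color $N$ has a single term, the oriented smoothing, and a circle of color $N$ has rank one. The endomorphisms of $\Theta$ have non-positive degree, and those of degree $0$ are scalars.
\end{enumerate}

\begin{lemma}
\label{lem:top}
$[\beta]$ is equivalent to a complex of braid-like webs in homological degrees at most $b$, with the following properties. The term of degree $b$ is one copy of $\Theta\{b\}$, and all terms of degree greater than $b-2m$ are sums of shifts of $\Theta$.
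\end{lemma}

\begin{proof}
Write the half twist on $k+1$ strands as $\Delta_{k+1} = \Delta_k\, \sigma_k \cdots \sigma_1$. By (W2) and induction on $k$, $[\Delta_k]$ is equivalent to a complex of braid-like webs whose top term is one copy of $\Theta_k\{\binom{k}{2}\}$, in degree $\binom{k}{2}$. Put $l = \binom{N}{2}$. Then $[\Delta]$ is built from $\Theta\{l\}$ in degree $l$ and a complex $\Delta'$ in degrees at most $l-1$.

Expand the $2m$ half twists of $\beta$ from the left, stopping at the first $\Theta$. This builds $[\beta]$ from the complexes
\[
    (\Delta')^{\otimes i} \otimes \Theta\{l\} \otimes [\Delta^{2m-i-1}\sigma_1 \cdots \sigma_{N-1}] \qquad (0 \leq i < 2m)
\]
and one further complex, which lies in degrees at most $b-2m$. By (W1), the $i$-th complex is equivalent to a complex of sums of shifts of $\Theta$ in degrees at most $b-i$. For $i=0$ it is $\Theta\{b\}$ in degree $b$.
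\end{proof}

\begin{proposition}
\label{prop:rankone}
For large $m$, both $\bH_N^{\,b}(\widehat{\beta})$ and $\bH_N^{\,b}(K_n(\beta))$ are one-dimensional.
\end{proposition}

\begin{proof}
Take $M = N$ and $P = x^N$, and use the complex of Lemma \ref{lem:top}. The space $\bH_N^{\,b}(\widehat{\beta})$ is a quotient of the reduced homology of $\widehat{\Theta}$. Since $\widehat{\beta}$ is a knot, all the variables $x_i$ act on it as zero. By (W3), its dimension is at most one.

The differential into degree $b$ has components between shifts of $\Theta$. None of them is an isomorphism. Otherwise $[\beta]$ would be equivalent to a complex in degrees less than $b$, whereas $[\beta] \otimes \Theta$ is equivalent to a non-zero object in degree $b$. By (W4), every non-zero component comes from a copy of $\Theta$ with a strictly smaller quantum shift. So the element of top quantum degree is not a boundary, and the dimension is exactly one.

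Next consider $K_n(\Theta)$. Slide the splitting vertices of $\Theta$ along the whole ribbon until they reach the base point, absorbing the twists of the ribbon by (W1). All remaining crossings are between edges of color $N$. By (W4), the reduced homology has the same total dimension as that of $\widehat{\Theta}$. The split injection $F_+$ of Lemma \ref{lem:ribbon} is therefore a quasi-isomorphism for $X = \Theta$.

Let $\kappa$ be the number of positive crossings outside the box; it does not depend on $m$. For $X = [\beta]$, filter the cone of $F_+$ by the terms of the complex in Lemma \ref{lem:top}. The copies of $\Theta$ contribute acyclic complexes. The other terms contribute only in degrees at most $b - 2m + \kappa$. So $F_+$ induces an isomorphism in degree $b$ as soon as $2m > \kappa + 1$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{restatetwo}
Let $N, n \geq 1$. For all sufficiently large $m$, the $(N, Nm+1)$-cable of $K_n$ has $d_N^{(k)} \neq 0$ for some $k \geq n$.
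\end{restatetwo}

\begin{proof}
Fix $m$ as in Proposition \ref{prop:rankone}, and take $P = x^M + cx^N$ with $M$ large. By Propositions \ref{prop:torsion} and \ref{prop:rankone}, both $H^b(\bC_P(\widehat{\beta}))$ and $H^b(\bC_P(K_n(\beta)))$ have rank one over $R = \CC[c]$.

The variables $x_i$ act as zero on $H^b(\bC_P(\widehat{\beta}))$. By Lemma \ref{lem:top} and (W3), this module is therefore generated by a single class $u$, of quantum degree
\[
    M(b + N - 1) + O(1).
\]
Since the rank is one, $u$ is not torsion. Put $z_\pm = F_\pm(u)$. By Lemma \ref{lem:ribbon}, these are non-torsion classes of the same bidegree. They lie in a graded module of rank one, so
\[
    z = z_+ - \lambda z_-
\]
is torsion for some $\lambda \in \CC^\times$.

The class $c^{n-1}z$ has quantum degree $M(b + N + 1 - 2n) + O(1)$, which lies in the window. By Proposition \ref{prop:split} and Lemma \ref{lem:ribbon}, its component in $H(C^+)$ is $c^{n-1}z_+$, which is non-zero. Hence $z$ is a torsion class that is not killed by $c^{n-1}$. The homology of $\bC_P(K_n(\beta))$ thus has a summand $R/(c^k)$ with $k \geq n$, and Proposition \ref{prop:torsion} gives $d_N^{(k)} \neq 0$.
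\end{proof}

\end{document}
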